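\documentclass[11pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PR}{\mathbb P}
\newcommand{\Sp}{\mathbb S}
\newcommand{\CO}{\mathcal C_0}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{#1}\ }
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\title{Sharp asymptotics for the volume of a typical Poisson--Voronoi cell in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the upper tail of the volume of the typical Poisson--Voronoi cell of $\R^3$ up to a factor tending to one. At unit intensity, the probability that the volume exceeds $v$ is equivalent to $Av^{-5/12}\exp(-8v+c\sqrt v)$ for two positive constants $A$ and $c$. The exponent $-5/12$ comes from the conformal anomaly of the Gaussian free field on the sphere. As a consequence, we obtain the centering in the Gumbel limit for the largest cell of a large cube.
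\end{abstract}

{\small\noindent\textit{MSC2020 subject classifications.} Primary 60D05; Secondary 52A22, 60F10, 82B24.\\
\textit{Key words and phrases.} Poisson--Voronoi tessellation, typical cell, precise large deviations, random surface, conformal anomaly.}

\tableofcontents

\section{Introduction and statement of the results}

When a three-dimensional Poisson--Voronoi tessellation is used to model a polycrystal or a foam, the first quantity of interest is the volume of its cells. The law of this volume has been studied since Gilbert \cite{Gil} and is still unknown. Exponential bounds on its tail appear in \cite{Gil,Zuy}. The exponential rate was found by Hug, Reitzner and Schneider \cite{HRS} in their work on Kendall's problem, and extended to general size functionals in \cite{HS}.

Calka, D'Errico and Enriquez \cite{CDE} recently obtained a true equivalent for the tail of another functional, the distance from the nucleus to the farthest vertex. They point out that only logarithmic estimates are available for the volume. The two problems differ in nature. A distant vertex is created by a fixed number of Poisson points, so that moment computations apply. A cell of large volume has a large number of facets, and its probability is the partition function of a random surface.

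Little is known beyond the exponential rate for events of this second kind. Bonnet, Calka and Reitzner \cite{BCR} bound the second-order term, up to constants, for the hitting functional of Poisson hyperplane cells. In the plane, Hilhorst \cite{Hil} derives an equivalent for the probability of having many sides, and den Hollander, Jansen, Koteck\'y and Pulvirenti \cite{HJKP} study the surface entropy of Widom--Rowlinson droplets. Both planar works use the cyclic order along the boundary, which has no counterpart in space.

Let $\Phi$ be a Poisson point process of unit intensity in $\R^3$. The typical cell is
\[
\CO=\{z\in\R^3:\ |z|\le |z-X|\text{ for all }X\in\Phi\}.
\]

\begin{theorem}\label{thm:main}
There are constants $A>0$ and $c>0$ such that, when $v\to\infty$,
\[
\PR(\Vol(\CO)\ge v)=A\,v^{-5/12}\,e^{-8v+c\sqrt v}\,\bigl(1+O(v^{-1/80})\bigr).
\]
The density of $\Vol(\CO)$ satisfies the same estimate with $8A$ in place of $A$.
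\end{theorem}

The factor $e^{-8v}$ is the probability that $\CO$ contains the centered ball of volume $v$. The factor $e^{c\sqrt v}$ is the entropy of the boundary. The power of $v$ has the following meaning. In units where facets have size of order one, the boundary is close to a sphere of radius $R\asymp v^{1/4}$. Its long waves behave like a Gaussian free field and contribute the factor $R^{1/3}$ that Cardy and Peschel \cite{CP} predict for a critical system of central charge one on a sphere. Passing from the mean height of the boundary to the volume costs $R^{-2}$, and $\frac14(\frac13-2)=-\frac5{12}$. The constants $A$ and $c$ depend on the local structure of the boundary, and we do not obtain them in closed form.

Otto \cite{Otto} proves Poisson limit theorems for large cells, with thresholds defined through the unknown tail. Theorem \ref{thm:main} provides these thresholds for the volume.

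\begin{theorem}\label{thm:max}
Let $M_n$ be the largest volume of a cell whose nucleus lies in a cube of volume $n$, and let
\[
b_n=\log n+c\sqrt{\frac{\log n}8}-\frac5{12}\log\frac{\log n}8+\frac{c^2}{16}+\log A .
\]
Then $\PR(8M_n\le b_n+x)\to\exp(-e^{-x})$ for every $x\in\R$.
\end{theorem}

To prove Theorem \ref{thm:main}, we tilt the cell by $e^{8\Vol}$ and add a potential which confines the waves of its boundary that are longer than some $\ell$. The confined surface has correlations of range about $\ell$. Using the projective maps of the ball, we show that its free energy per unit area is, with high precision, a polynomial in the curvature $R^{-2}$. This works for $\ell\ll R^{8/15}$. We then show that removing the potential costs exactly a Gaussian determinant, which works for $\ell\gg R^{1/2}$. The proof rests on the overlap of these two ranges. Our estimates leave no such overlap in higher dimension, and we make no claim there.

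Several tools come from elsewhere. The coordinates are a version of the parabolic scaling of \cite{CSY}, and the convexity behind Lemma \ref{lem:coupling} is that of Firey's $p$-means \cite{Fir}. Part (b) of that lemma is an instance of the transport inequality in \cite{Cor}. The energy estimate of Section \ref{sec:mixing} is in the spirit of \cite{FS}, and the integration by parts of Section \ref{sec:gauss} plays the role of the loop equations of \cite{Joh}.

Section \ref{sec:tilt} introduces the tilted laws and establishes their flatness and their decay of correlations. Section \ref{sec:curv} treats the dependence on the curvature. Section \ref{sec:gauss} computes the exponent and concludes the proof of Theorem \ref{thm:main}. Section \ref{sec:max} contains the proof of Theorem \ref{thm:max}.

\section{The boundary of a large cell as a random surface}\label{sec:tilt}

Put $V=8\Vol(\CO)$, and let $r_-$ and $r_+$ be the least and the greatest distance from $0$ to $\partial\CO$. We use two results of \cite{HRS}, see also \cite{HS}: for every $\delta>0$ there is $\delta'>0$ such that, as $a\to\infty$,
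\begin{equation}\label{eq:HRS}
\log\PR(V\ge a)\sim-a,\qquad \PR(r_+\ge(1+\delta)r_-\mid V\ge a)=O(e^{-\delta'a}).
\end{equation}

Throughout, $R_0$ is large, $R\in[R_0,4R_0]$, and
\[
u=\tfrac{4\pi}3R^4,\quad q=\tfrac13R^2,\quad K=R^{-2},\qquad
\ell_0=R_0^{1/4},\quad \ell_1=R_0^{13/25},\quad D=\log^5R_0 .
\]
The letter $C$ denotes a constant and $L$ a fixed power of $\log R$. Both may change at each occurrence. A quantity is \emph{negligible} if it is $O(R^{-k})$ for every $k$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability. All estimates are uniform in $R$ and in the parameters introduced below.

\subsection{Heights and tilted laws}

Let $\Sp$ be the sphere of radius $R$ with its area measure. The cap $B(y,r)$ of chordal radius $r\le 2R$ has area $\pi r^2$. Integrals are over $\Sp$ unless stated otherwise.

We rescale the cell to $\cP=2R^{-4/3}\CO$, so that $V=R^4\Vol(\cP)$. For $y\in\Sp$ and $\tau>0$, the point $\tau y/R$ has \emph{direction} $y$ and \emph{height} $h=q(\tau^3-1)$. We give the same coordinates to the plane through this point orthogonal to $y$. Then $dy\,dh$ is $R^4$ times Lebesgue measure. The rescaled bisecting planes form a Poisson process $\Pi$ of intensity $dx\,dh$ on $\Sp\times(-q,\infty)$.

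We cut $\cP$ by the ball of height $R^2$. With $\gamma(x,y)=(\cos\angle(x,y))_+^{-3}$, the heights $f$ of the boundary points and $f^*$ of the support planes of the resulting body are given by
\[
q+f(y)=(q+R^2)\wedge\min_{(x,h)\in\Pi}(q+h)\gamma(x,y),\qquad
q+f^*(x)=\max_y\frac{q+f(y)}{\gamma(x,y)} .
\]
They depend only on the points of $\Pi$ below height $R^2$, as do all events and densities to which we apply Lemma \ref{lem:coupling}. We call \emph{facets} the points of $\Pi$ which carry a facet of the body. We write $Ty$ for the direction $x$ of the facet seen in direction $y$.

Let $\cA=\{\sup|f|\le R^2/100\}$, $\varphi=q\log(1+f/q)$ and $\Gamma=q\log\gamma$. On $\cA$ we have $V=u+\int f$ and, for almost every $y$,
\begin{equation}\label{eq:T}
Ty=R\frac{y-\nabla\varphi(y)}{|y-\nabla\varphi(y)|},\qquad
\gamma(Ty,y)=\Bigl(1+\frac{|\nabla\varphi(y)|^2}{R^2}\Bigr)^{3/2},\qquad \angle(Ty,y)\le\tfrac14 .
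\end{equation}
Moreover $\varphi(y')\le\varphi(y)+\Gamma(Ty,y')-\Gamma(Ty,y)$, and the second derivatives of $\Gamma$ are bounded by an absolute constant for angles up to $1$. Moving from $y$ in the direction of $-\nabla\varphi$, we deduce that
\begin{equation}\label{eq:semi}
\sup|\nabla\varphi|^2\le C\osc\varphi\qquad\text{on }\cA .
\end{equation}
In particular, if $|f|\le L$, then $|f^*|$, $|\nabla\varphi|$ and $|Ty-y|$ are at most $L$.

Write $\Pi+g$ for the process obtained by replacing each $(x,h)$ by $(x,h+g(x))$. If $|g|\le1$ and $F$ vanishes on configurations with a point below $-q/2$, then
\begin{equation}\label{eq:shift}
\E F(\Pi+g)=e^{\int g}\,\E F(\Pi).
\end{equation}

Fix a smooth function $\varrho\ge0$ vanishing on $[1,\infty)$, with $\pi\int_0^1\varrho=1$. The kernel $\eta_\ell(x,y)=\ell^{-2}\varrho(|x-y|^2/\ell^2)$ defines a symmetric Markov operator on $\Sp$. Let $U$ be the convex $C^1$ function equal to $s^2/(2\ell^2)$ for $|s|\le\ell^2/2$ and affine on each of the two remaining half-lines. For a symmetric Markov operator $\eta$, set
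\[
\Psi(f)=\int f-\int U(\eta f).
\]
This functional is concave and increasing, with derivative $\Psi'=1-\eta\,U'(\eta f)\in[\frac12,\frac32]$. We study the probability measures
\begin{equation}\label{eq:mu}
d\mu=Z^{-1}e^{u+\theta\Psi(f)}\,\mathbf 1_{\{\Pi\text{ has no point below }-h_*\}}\,d\PR
\end{equation}
in three families, all invariant under rotations:
\begin{itemize}
\item[(I)] $\theta=1$, $h_*=q/2$, $\ell=\ell_1$ and $\eta f=t\,\eta_\ell f+\frac{1-t}{4\pi R^2}\int f$ with $t\in[0,1]$; here we write $Z=Z_t$;
\item[(II)] $\theta=1$, $h_*=q/2$, $\ell\in[\ell_0,\ell_1]$ and $\eta=\eta_\ell$;
\item[(III)] $\theta\in[0,1]$, $h_*=D$, $\ell=\ell_0$ and $\eta=\eta_\ell$.
\end{itemize}
They lead from a tilt by a function of the volume, at $t=0$, to a Poisson process, at $\theta=0$.

\subsection{A coupling inequality}

For two configurations $\Pi_1,\Pi_2\in\cA$, put $w=\varphi_2-\varphi_1$ and define the non-negative quantities
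\begin{align*}
\beta(y)&=\sup_{y'}\bigl[\varphi_2(y')-\varphi_2(y)-\Gamma(T_1y,y')+\Gamma(T_1y,y)\bigr],\\
\cB&=\int\beta+\int\bigl[U(\eta f_2)-U(\eta f_1)-U'(\eta f_1)\,\eta(f_2-f_1)\bigr].
\end{align*}

\begin{lemma}\label{lem:coupling}
\emph{(a)} The functions $a\mapsto\PR(V\ge a)$ and $a\mapsto\mu(f(y)\ge a)$ are log-concave.

Let $\nu=F\mu$ be a probability measure with $\log F$ bounded, and let $\varepsilon>0$. There is a coupling $(\Pi_1,\Pi_2)$ of $\mu$ and $\nu$ with the following properties.

\emph{(b)} If $\theta=1$, then $\E[\cB;\cA^2]\le4\log\sup F+\varepsilon$.

\emph{(c)} If $\theta>0$, if $\chi:\Sp\to[0,1]$, and if $F$ depends only on the points $(x,h)$ with $\chi(x)=0$, then
\[
\E\Bigl[\int\Bigl(\tfrac14\chi(T_1y)\beta+(f_2-f_1)\bigl(\chi(T_1y)\Psi_1'-\chi(T_2y)\Psi_2'\bigr)\Bigr)dy;\ \cA^2\Bigr]
\le CR^4\bigl(\mu(\cA^c)+\nu(\cA^c)\bigr)+\varepsilon .
\]
\end{lemma}

\begin{proof}
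\step{Step 1. Reduction to finitely many heights.}
Partition $\Sp$ into sets $S_i$ of small diameter, and keep only the lowest point $(x_i,h_i)$ over each $S_i$. The heights are independent shifted exponential variables of rates $|S_i|$, and are independent of the directions.

As the diameters tend to $0$, all points below a fixed height are kept with probability tending to $1$. The conditional expectation, given $(x_i)$, of a bounded function of these points converges in $L^1$ to its expectation. Indeed, this holds for continuous functions, since moving $x_i$ within $S_i$ has a vanishing effect, and it extends by density. Hence tilting conditionally on $(x_i)$ produces laws which converge to $\mu$ and $\nu$ in total variation. The integrands in (b) and (c) are bounded for fixed $R$, so it suffices to argue with fixed directions, at the price of the error $\varepsilon$.

With fixed directions, the heights have under $\mu$ a density proportional to $e^{-H}$ on $\prod_i(-h_*,\infty)$, where
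\[
H=\sum_i|S_i|h_i-\theta\Psi(f),\qquad \partial_iH=|S_i|-\theta\int_{\{Ty=x_i\}}\Psi'(y)\gamma(x_i,y)\,dy .
\]
Both $f(y)$ and $V$ are concave functions of the heights, and $H$ is convex and Lipschitz. Pr\'ekopa's theorem that marginals of log-concave functions are log-concave \cite{Pre} gives (a).

\step{Step 2. The Knothe coupling.}
Let $X$ and $Y$ have densities proportional to $e^{-H}$ and $Fe^{-H}$. Given their first $i-1$ coordinates, let $p$ and $\tilde p$ be the conditional densities of $X_i$ and $Y_i$. Set $Y_i=\tau(X_i)$, where $\tau$ is the increasing map sending $p$ to $\tilde p$. Both densities are within constant factors of the same exponential density. Hence $\tau$ fixes $-h_*$, and $\tau-\mathrm{id}$ and $\log\tau'$ are bounded. Since $-p'/p=\E[\partial_iH(X)\mid X_1,\dots,X_i]$, an integration by parts gives
\begin{equation}\label{eq:knothe}
\E[(Y_i-X_i)\partial_iH(X)]=\E[\tau'-1]\ge\E\log\tau'=\E\log p(X_i)-\E\log\tilde p(Y_i).
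\end{equation}
Summing over $i$, with $F$ normalized conditionally on the directions, we get
\begin{equation}\label{eq:breg}
\E\bigl[H(Y)-H(X)-\nabla H(X)\cdot(Y-X)\bigr]\le\E\log F(Y).
\end{equation}
If $F$ does not depend on $h_i$, then \eqref{eq:knothe} also holds with the roles of $X$ and $Y$ exchanged. Adding the two inequalities, we get in the setting of (c)
\begin{equation}\label{eq:local}
\E\sum_i\chi(x_i)(Y_i-X_i)\bigl(\partial_iH(Y)-\partial_iH(X)\bigr)\le0 .
\end{equation}

\step{Step 3. Geometric form of the inequalities.}
Let $T_1y=x_i$. For every $y'$ we have $(q+Y_i)\gamma(x_i,y')\ge q+f_2(y')$. Hence $(q+Y_i)\gamma(x_i,y)\ge(q+f_2(y))e^{\beta(y)/q}$, and on $\cA^2$
\[
(Y_i-X_i)\gamma(x_i,y)\ge f_2(y)-f_1(y)+\tfrac12\beta(y).
\]
Similarly, $(X_j-Y_j)\gamma(x_j,y)\ge f_1(y)-f_2(y)$ if $T_2y=x_j$.

The integrand of \eqref{eq:breg} is therefore at least $\cB/4$ on $\cA^2$. It is non-negative everywhere by convexity, which proves (b). The sum in \eqref{eq:local}, divided by $\theta$, is at least the integral in (c) on $\cA^2$. It is at least $-CR^4$ everywhere, because $(Y_i-X_i)\gamma(x_i,y)\ge-q-f_1(y)$, and likewise for $j$. This proves (c).
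\end{proof}

The next lemma shows that $\beta$ controls $\nabla w$.

\begin{lemma}\label{lem:grad}
Let $\Pi_1,\Pi_2\in\cA$ with $|\nabla\varphi_2|\le G$. If $s:\Sp\to[0,1]$ is Lipschitz with $|\nabla s|\le\frac12$, then
\[
\int s|\nabla w|\le C\int_{\{s>0\}}\beta+C\int s^2+CG\int s|\nabla s| .
\]
\end{lemma}

\begin{proof}
Let $y\mapsto y_a$ be the rotation of angle $a/R$ about a coordinate axis, with generator $\Omega$. As $|\nabla w|^2$ is the sum of $(\Omega w)^2$ over the three axes, it suffices to bound $\int s|\Omega w|$. With $s=s(y)$, put $r_\pm=\varphi_2(y_{\pm s})-\varphi_2(y)\mp s\,\Omega\varphi_2(y)$. The bound on the second derivatives of $\Gamma$ gives $r_\pm\le Cs^2$ and $\beta\ge\pm s\,\Omega w+r_\pm-Cs^2$. Thus
\[
\beta\,\mathbf 1_{s>0}\ge s|\Omega w|+r_++r_--Cs^2 .
\]
On one orbit, parametrized by $a$, we have $\int(r_++r_-)\,da=\int\varphi_2'(b)\,(s(a_-)-s(a_+))\,db$, where $[a_-,a_+]=\{a:|a-b|\le s(a)\}$. Since $|s(a_-)-s(a_+)|\le\int_{a_-}^{a_+}|s'|$, this is at least $-2G\int s|s'|\,da$. We conclude by integrating over the orbits.
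\end{proof}

A \emph{cutoff} of $B(z,r)$ is a $(1/r)$-Lipschitz function $\zeta$ with $\mathbf 1_{B(z,r)}\le\zeta\le\mathbf 1_{B(z,2r)}$. For $r\ge1$, the choice $s=\zeta/(2r)$ gives
\begin{equation}\label{eq:cap}
r^{-1}\int_{B(z,r)}|\nabla w|\le C(\cB+1+G/r).
\end{equation}

\begin{lemma}\label{lem:conc}
Let $\theta=1$ and let $\cG\subset\cA$ hold w.o.p. Suppose that $|Y|\le R^C$ on $\cG$, and that $|Y(\Pi_1)-Y(\Pi_2)|\le a(1+\cB)$ on $\cG^2$ for some $a\ge R^{-C}$. Then
\[
\mu\bigl(\cG,\ |Y-\E_\mu[Y\mid\cG]|>5a\log^2R\bigr)\le2e^{-\log^2R}.
\]
\end{lemma}

\begin{proof}
Otherwise one of the two one-sided deviation events, say $\mathcal E\subset\cG$, has probability at least $e^{-\log^2R}$. Apply Lemma \ref{lem:coupling}(b) with $F$ proportional to $\mathbf 1_{\mathcal E}+\varepsilon$ and let $\varepsilon\to0$. This bounds $|\E_\mu[Y\mid\mathcal E]-\E_\mu[Y\mid\cG]|$ by $a(1+4\log^2R)$ plus a negligible term, a contradiction.
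\end{proof}

\subsection{Flatness of the boundary}

\begin{proposition}\label{prop:flat}
In families \emph{(I)} and \emph{(II)}, $\sup|f|\le C\log^4R$ w.o.p. In family \emph{(III)}, $\sup|f|\le L$ w.o.p.
\end{proposition}

\begin{proof}
The first three steps concern families (I) and (II).

\step{Step 1. The event $\cA$.}
With probability $e^{-u}$ we have $f\ge0$, and then $\Psi\ge0$. Hence $Z\ge1$. Let
\[
\psi(a)=a-u-4\pi R^2\,U\Bigl(\frac{a-u}{4\pi R^2}\Bigr).
\]
By Jensen's inequality, $\Psi(f)\le\psi(V)\le V-u-\frac12|V-u|+CR^2\ell^2$, and $R^2\ell^2=o(u)$. Split $e^u\E e^{\psi(V)}$ according to the integer part of $V$. By \eqref{eq:HRS}, the cells with $|V-u|>\delta u$ or $r_+\ge(1+\delta)r_-$ give a contribution exponentially small in $u$. For small $\delta$, all other cells belong to $\cA$. Therefore, for some $\delta'>0$,
\begin{equation}\label{eq:kendall}
\mu(\cA^c)\le e^u\,\E[e^{\psi(V)};\cA^c]\le e^{-\delta'u}.
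\end{equation}

\step{Step 2. The oscillation.}
Suppose that $\cG=\cA\cap\{|\nabla\varphi|\le G\}$ holds w.o.p. By \eqref{eq:T}, this is true for $G=R$. For $r=2^{1-j}R\ge1$, $j\ge0$, let $Y$ be the difference between the averages of $\varphi$ over $B(z,r)$ and $B(z,r/2)$. Rotation invariance gives $\E_\mu[Y\mid\cG]=0$. By the $L^1$ Poincar\'e inequality and \eqref{eq:cap}, Lemma \ref{lem:conc} applies with $a=C(1+G/r)$.

Sum over $r$, let $z$ run through a $1$-net, and use $|\nabla\varphi|\le G$ below scale one. Outside an additional event of probability $R^3e^{-\log^2R}$, we obtain
\[
\osc\varphi\le C(G+\log R)\log^2R .
\]
By \eqref{eq:semi}, we may replace $G$ by $C(G+\log R)^{1/2}\log R$. After $O(\log\log R)$ repetitions we reach $G=C\log^2R$, and hence $\osc f\le C\log^4R$ w.o.p.

\step{Step 3. The level.}
Consider the event where $\cA$ holds, $\osc f\le C\log^4R$ and $\min f\ge2$. Lowering all heights by $1$ changes $f$ by $-1+O(L/R^2)$. As $U'\ge\ell^{-2}$ on $[1,\infty)$, the change of $\Psi$ is at least $-4\pi R^2+4\pi R^2\ell^{-2}-L$. By \eqref{eq:shift}, the event has $\mu$-probability at most $\exp(L-4\pi R^2\ell^{-2})$. The case $\max f\le-2$ is treated by raising the heights. This proves the first assertion.

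\step{Step 4. Family (III).}
At $\theta=1$, the law is one of family (II) conditioned on an event which holds w.o.p. Since $\E_\mu\Psi=\partial_\theta\log Z$ increases with $\theta$, we have $\E_\mu\Psi\le LR^2$ for all $\theta$. From $f\ge-D$ and $U(s)\le|s|/2$ we get $\Psi\ge\int(f/2-D)$, so that $\E_\mu[f(y)+D]\le L$. Markov's inequality and Lemma \ref{lem:coupling}(a) then give $\mu(f(y)+D\ge jL)\le2^{-j}$ for $j\ge1$.

Thus $f\le L$ on a $1$-net w.o.p. The facet seen at a point of the net has height at least $-D$, so its direction is within distance $L$ of that point. Its plane forces $f\le L$ on the surrounding unit cap.
\end{proof}

\subsection{Counting facets}

We write $N(a)$ for the sum of $a(x,h)$ over the facets. The \emph{depth} of a facet $(x,h)$ is $f^*(x)-h$, where $f^*$ is computed after removing this facet from $\Pi$. For a cap $B$ and $\sigma\in(0,1]$, let $n_\sigma(B)$ be the number of facets over $B$ with depth less than $\sigma$.

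\begin{lemma}\label{lem:facets}
\emph{(a)} W.o.p.\ there are at most $L$ facets over every unit cap. Moreover $\E_\mu n_\sigma(B)\le\sigma|B|$, and $n_\sigma(B)\le L(1+\sigma|B|)$ w.o.p.

\emph{(b)} Let $a$ be $1$-Lipschitz, bounded by $1$, and zero for $x\notin B$. Let $B^+$ be the $L$-neighborhood of $B$. If $|f_1|,|f_2|\le L$, then
\[
|N_1(a)-N_2(a)|\le Cn_{\sigma,1}(B)+Cn_{\sigma,2}(B)+L\sigma^{-3}\int_{B^+}(|\nabla w|+|w|).
\]
The term $|w|$ can be omitted when $a$ depends on $x$ only.
\end{lemma}

\begin{proof}
(a) Adding points decreases the density \eqref{eq:mu}. Mecke's formula therefore gives, for $F\ge0$,
\[
\E_\mu\sum_{p_1,\dots,p_m\in\Pi\text{ distinct}}F(p_1,\dots,p_m;\Pi\setminus\{p_1,\dots,p_m\})\le\int\E_\mu F(p_1,\dots,p_m;\Pi)\,dp_1\cdots dp_m .
\]
So factorial moments are at most the Poisson ones. With Proposition \ref{prop:flat}, this gives the first claim.

Call a set of $m$ points over $B$ \emph{shallow} if, after removing all of them, each satisfies $f^*(x)-\sigma<h<f^*(x)$. The mean number of shallow sets is at most $(\sigma|B|)^m/m!$. For $m=1$ this is the second claim. For $m=\lceil(1+\sigma|B|)\log^2R\rceil$ it is negligible. Given the first claim, it remains to show that, when $|f|\le L$, facets of depth less than $\sigma$ with directions more than $L$ apart form a shallow set.

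Suppose that this fails at the facet $(x,h)$. After the joint removal, the body then contains a segment from this facet to the plane $(x,h+\sigma)$. This segment leaves the body obtained by removing $(x,h)$ alone. It does so at a point $z$ of another removed plane $(x',h')$. The ray from $0$ to $z$ crosses the facet $(x,h)$, so $z$ has height at most $L$. As $h,h'\ge-L$, both $x$ and $x'$ are within distance $L$ of the direction of $z$, a contradiction.

(b) We may assume $a\ge0$. Let $(x,h)$ be a facet of $\Pi_1$ over $B$ with depth at least $\sigma$. In some direction $y$, its plane is lower than all other planes by at least $\sigma$. The planes seen near $y$ have $L$-Lipschitz heights there. Hence $T_1=x$ on a cap $B_x\subset B^+$ of radius $\sigma/L$.

Let $(x',h')$ be another facet with $|x-x'|\le1$. The function $q\log\frac{q+h'}{q+h}+\Gamma(x',\cdot)-\Gamma(x,\cdot)$ is at least $\sigma/2$ at $y$. It is non-positive where $(x',h')$ is seen, and its gradient is $O(|x-x'|)$. So $x$ is at distance at least $\sigma/L$ from all other facet directions.

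Choose a direction in $B_x$ where $|\nabla w|+|w|$ is at most its average $e_x$ over $B_x$. By \eqref{eq:T}, the facet of $\Pi_2$ seen there is within distance $Le_x$ of $(x,h)$. This assignment is injective on the facets with $e_x\le\sigma/L$, for a large enough $L$. For the others, $a(x,h)\le Le_x/\sigma$. Since the caps $B_x$ are disjoint, summation bounds $N_1(a)-N_2(a)$ as claimed. We then exchange the two configurations. If $a$ depends on $x$ only, the same argument works with $|\nabla w|$ alone.
\end{proof}

\subsection{Decay of correlations}\label{sec:mixing}

From now on, $\cG$ is the event that $-D\le f\le L$ and that there are at most $L$ facets over every unit cap. It holds w.o.p. Let $o=(0,0,R)$ and $\Lambda=\ell\log^3R$.

A variable is \emph{local at $z$} if it equals $N(a)+W(f|_{B(z,C\ell)})$ on $\cG$, where $a$ vanishes for $x\notin B(z,C\ell)$. We require $a$ and $W$ to be bounded by $R^C$ and $R^C$-Lipschitz, with the uniform norm in the case of $W$.

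\begin{proposition}\label{prop:mix}
Consider family \emph{(II)}, or family \emph{(III)} with $\theta>0$. Let $F_1$ and $F_2$ be products of a bounded number of local variables, at points of $B(o,r)$ for $F_1$ and at points outside $B(o,r+\Lambda)$ for $F_2$. Then their covariance under $\mu(\cdot\mid\cG)$ is negligible.
\end{proposition}

\begin{proof}
Let $B=B(o,r+C\ell)$ with $C$ large, and let $\chi_0(y)=\exp(-\operatorname{dist}(y,B)/(C_0\ell))$, with a constant $C_0\ge1$ chosen below. Put $\chi=(\chi_0-e^{-\log^2R})_+$.

Since $|Ty-y|\le L$ on $\cG$, the variable $F_2$ agrees on $\cG$ with a function of the points with $\chi(x)=0$, bounded by some $R^{C_1}$. We replace $F_2$ by this function, and use the coupling of Lemma \ref{lem:coupling} with $F$ proportional to $2R^{C_1}+F_2$. Then $\cG$ holds w.o.p.\ under $\nu$ as well. It suffices to show that $\E[|F_1(\Pi_1)-F_1(\Pi_2)|;\cG^2]$ is negligible. Set
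\[
I_0=\ell^{-2}\int\chi_0w^2,\qquad I_1=\ell^{-1}\int\chi_0|w||\nabla w|,\qquad I=\int\chi_0\beta+\ell^{-2}\int\chi_0(\eta w)^2 .
\]
The constants $C$ in the next two steps do not depend on $C_0$.

\step{Step 1. Upper bound for $I$.}
In Lemma \ref{lem:coupling}(c) we may replace $\chi$ by $\chi_0$ and $\cA$ by $\cG$, with a negligible error. On $\cG^2$ we have
\[
f_2-f_1=w\,(1+O(L/R^2)),\qquad\Psi_1'-\Psi_2'=\ell^{-2}\eta^2(f_2-f_1),\qquad|\chi_0(T_1y)-\chi_0(T_2y)|\le\frac{C\chi_0|\nabla w|}{C_0\ell}.
\]
Also, $\chi_0$ varies by a factor $1+O(1/C_0)$ over distances up to $\ell$. By the symmetry of $\eta$, the integral in (c) is therefore at least $I/8-C(I_0+I_1)/C_0$. Thus $\E[I;\cG^2]\le CC_0^{-1}\E[I_0+I_1;\cG^2]$, up to a negligible term.

\step{Step 2. Lower bound for $I$.}
The inequality $(a-b)^2\le2\bigl|a|a|-b|b|\bigr|$ gives
\[
w(y)^2\le2(\eta w(y))^2+4\int\eta(y,y')\bigl|w|w|(y)-w|w|(y')\bigr|\,dy' .
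\]
The $L^1$ Poincar\'e inequality for $w|w|$ then yields $I_0\le2I+CI_1$.

Next apply Lemma \ref{lem:grad} with $s=\delta\ell^{-1}\zeta|w|$, where $\zeta$ is a cutoff of $B(z,\ell)$ and $\delta\in(0,1)$. Since $G\le L=o(\ell)$, its last term is absorbed by the left-hand side and by $C\delta^2\ell^{-2}\int_{B(z,2\ell)}w^2$. Integrating against $\ell^{-2}\chi_0(z)\,dz$, we get $\delta I_1\le CI+C\delta^2I_0$. For a small constant $\delta$, the two bounds give $I_0+I_1\le CI$ on $\cG^2$.

\step{Step 3. Conclusion.}
For $C_0$ large, Steps 1 and 2 show that $\int_B(\beta+w^2)$ has negligible expectation on $\cG^2$. Let $B'$ be $B$ with its radius reduced by $\ell$. The same conclusion holds for $\sup_{B'}|w|$, because $w$ is $L$-Lipschitz. It holds for $\int_{B'}|\nabla w|$ by Lemma \ref{lem:grad}, with $s$ supported in $B$ and equal to $R^{-k}$ on $B'$, for arbitrary $k$. Finally we apply Lemma \ref{lem:facets} with $\sigma=R^{-k}$ to each factor of $F_1$, noting that $\nu\le3\mu$.
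\end{proof}

\section{Dependence on the curvature: the free energy of the confined cell}\label{sec:curv}

We call a function of $R\in[R_0,4R_0]$ \emph{regular} if it equals $R^2Q(R^{-2})+O(R^{-1/20})$ for a polynomial $Q$ of degree less than $300$. The polynomial may depend on $R_0$, but the constant in the error may not.

\begin{proposition}\label{prop:reg}
The function $\log Z_1$ is regular.
\end{proposition}

\begin{proof}
Step 1 reduces the claim to the study of a local expectation. In Step 2 we represent the laws for neighboring radii on one probability space. Steps 3 and 4 estimate the likelihood ratio, and Step 5 bounds a derivative of high order.

\step{Step 1. Reduction to a local expectation.}
In family (III), $\log Z=4\pi R^2D$ at $\theta=0$. By Proposition \ref{prop:flat}, its value at $\theta=1$ differs negligibly from that of family (II) at $\ell_0$. Family (II) ends with $Z_1$. By rotation invariance, the derivative of $\log Z$ along these two families is $4\pi R^2\,\E_\mu\mathcal O$ up to a negligible error, where
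\[
\mathcal O=\eta f(o)-\frac{(\eta f(o))^2}{2\ell^2}\ \text{ in (III)},\qquad
\mathcal O=-\partial_\ell\frac{(\eta_\ell f(o))^2}{2\ell^2}\ \text{ in (II)}.
\]
Fix $\ell$ and $\theta>0$, and regard $\E_\mu\mathcal O$ as a function $M(K)$ of the curvature. We will show that $M$ is within $O(R^{-14})$ of a polynomial of degree less than $300$. That polynomial can then be taken to interpolate $M$ at fixed equidistant nodes, and integration in $\theta$ and $\ell$ proves the proposition.

\step{Step 2. A projective change of variables.}
Rescale $\cP$ so that the sphere of height $-D$ becomes the unit sphere. On $\cG$, the resulting polytope $\cP'$ contains the unit ball. A point $z$ now has height given by $q+h=(q-D)|z|^3$. We represent the plane $\{\langle\cdot,z\rangle=1\}$ by its pole $z$, for which $q+h=(q-D)|z|^{-3}$. The measures $dy\,dh$ on points and $dx\,dh$ on planes become
\[
K^{-2}(1-3DK)\,dz\qquad\text{and}\qquad K^{-2}(1-3DK)|z|^{-6}\,dz .
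\]
For $|s|\le R^{-10}$, put $\omega(z)=(1+s(1-z_3)/2)^{-1}$ and
\[
g_s(z)=(0,0,1)+\omega(z)\bigl(\sqrt{1+s}\,z_1,\ \sqrt{1+s}\,z_2,\ (1+s)(z_3-1)\bigr).
\]
This projective map has Jacobian $(1+s)^2\omega^4$, and a direct computation gives
\begin{equation}\label{eq:proj}
\langle g_sz,g_sz'\rangle-1=(1+s)\,\omega(z)\omega(z')\,(\langle z,z'\rangle-1).
\end{equation}
So $g_s$ preserves the unit ball and maps the poles of the facets of $\cP'$ to those of $g_s\cP'$.

We regard $g_s\cP'$ as a cell of the model with curvature $K(1+s)$. The measures of that model on points and on planes, pulled back by $g_s$, have densities
\[
J_s(z)=\omega(z)^4\,\frac{1-3DK(1+s)}{1-3DK},\qquad J_s^*(z)=J_s(z)\frac{|z|^6}{|g_sz|^6}
\]
with respect to $dy\,dh$ and $dx\,dh$. With $\bar y=y/R$, its area measure has density $\omega(\bar y)^2$. By \eqref{eq:proj}, the squared distance in that model between the directions of $g_s\bar y$ and $g_sz$ is
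\[
d_s^2(y,z)=\frac2{K|g_sz|}\Bigl(\omega(\bar y)\omega(z)(1-\langle\bar y,z\rangle)+\frac{\omega(z)^2(|z|^2-1)}{1+|g_sz|}\Bigr).
\]
Hence its smoothed height in the direction of $g_s\bar y$ is
\[
m_s(y)=-D+\int\!\!\int_{-D}^{f(y')}\ell^{-2}\varrho\bigl(d_s^2(y,z)/\ell^2\bigr)J_s(z)\,dh\,dy',
\]
where $z$ is the point with coordinates $(y',h)$. Let $\mathcal O_s$ be $\mathcal O$ with $m_s(o)$ in place of $\eta f(o)$.

By Mecke's formula, the set of facets has on $\cG$ a density proportional to $\exp(-\int f^*+\theta\Psi)$ with respect to $\prod dx_i\,dh_i$. Accordingly, we put
\[
\cL_s=N(\log J_s^*)-\int\!\!\int_{-D}^{f^*(x)}J_s^*\,dh\,dx+\theta\int\!\!\int_{-D}^{f(y)}J_s\,dh\,dy-\frac\theta{2\ell^2}\int\omega(\bar y)^2m_s(y)^2\,dy .
\]
The map $g_s$ preserves the condition $f\ge-D$, and it moves directions and heights by $o(1)$. So if the power $L$ defining $\cG$ is large enough, the image of $\cG$ holds w.o.p.\ at curvature $K(1+s)$. Therefore $M(K(1+s))$ differs negligibly from
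\[
\widetilde M(s)=\frac{\E_\mu[\mathcal O_s\,e^{\cL_s-\cL_0}\mid\cG]}{\E_\mu[e^{\cL_s-\cL_0}\mid\cG]} .
\]

\step{Step 3. Derivatives in $s$.}
All the points and poles involved satisfy $|z|^2-1=O(LK)$. Consider those lying over $B(o,r)$, with $\ell\le r\le2R$. They satisfy $1-z_3=O(Kr^2)$. By \eqref{eq:proj}, the functions $\omega$, $|g_sz|$, $J_s$ and $J_s^*$ then extend analytically to $|s|\le(CKr^2)^{-1}$, where they stay close to $1$. On the same disc, $d_s^2/\ell^2$ is analytic and bounded whenever $d_0\le2\ell$. Cauchy's inequalities bound the $j$-th derivatives of all these functions by $C(Kr^2)^j$.

Taking $r=2R$, we see that $\cL_s-\cL_0=o(1)$, and that the derivatives of $\widetilde M$ up to order $301$ are at most $R^C$ for $|s|\le R^{-10}$.

Let $\cL^{(j)}$ and $\mathcal O^{(j)}$ denote derivatives at $s=0$. The variables $\mathcal O^{(j)}$ are local at $o$. A smooth partition of unity at scale $\ell$, inserted in each of the four terms, writes $\cL^{(j)}$ as a sum of at most $R^2$ local variables. Let $\cL_o^{(j)}$ be the sum of those attached to points of $B(o,301\Lambda)$. On $\cG$,
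\begin{equation}\label{eq:crude}
|\mathcal O^{(j)}|\le L(K\Lambda^2)^j,\qquad|\cL_o^{(j)}|\le L\Lambda^2(K\Lambda^2)^j .
\end{equation}
Both bounds are at most $LR^{-j/20}$, except for $\cL_o^{(1)}$ in family (II).

\step{Step 4. Concentration of $\cL_o^{(1)}$ in family (II).}
At $s=0$, both $\partial_sJ_s$ and $\partial_sJ_s^*$ equal $-K|x-o|^2+O(LK)$ over the direction $x$. The last term of $\cL_s$ contributes $O(LK\Lambda^2)$. Hence
\[
\cL_o^{(1)}=-CK\Lambda^2\,Y+O(LK\Lambda^2),\qquad Y=N(a)-\int a\,(f^*-f),
\]
where $a:\Sp\to[0,1]$ is $1$-Lipschitz and supported in $B=B(o,302\Lambda)$.

Let $\sigma=\Lambda^{-1/4}$. We compare two configurations in $\cG\cap\{n_\sigma(B)\le L\sigma\Lambda^2\}$, an event which holds w.o.p. Up to $O(L/R^2)$, the difference $f^*(x)-f(x)$ is the maximum of $\varphi(y)-\varphi(x)-\Gamma(x,y)$ over $y\in B(x,L)$. This maximum changes by at most the oscillation of $w$ on $B(x,L)$. Since $w$ is $L$-Lipschitz, Poincar\'e's inequality bounds the cube of that oscillation by $L\int_{B(x,L)}|\nabla w|$. The oscillation is thus at most $\sigma+L\sigma^{-2}\int_{B(x,L)}|\nabla w|$.

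Together with Lemma \ref{lem:facets}(b) and \eqref{eq:cap}, this gives
\[
|Y(\Pi_1)-Y(\Pi_2)|\le L\sigma\Lambda^2+L\sigma^{-3}\Lambda(1+\cB)\le L\Lambda^{7/4}(1+\cB).
\]
By Lemma \ref{lem:conc}, $\cL_o^{(1)}$ is w.o.p.\ within $LK\Lambda^{15/4}\le LR^{-1/20}$ of a deterministic number.

\step{Step 5. Cumulants.}
We have $\widetilde M(s)=\partial_\varepsilon\log\E_\mu[e^{\varepsilon\mathcal O_s+\cL_s-\cL_0}\mid\cG]$ at $\varepsilon=0$. So $\widetilde M^{(300)}(0)$ is a fixed linear combination of joint cumulants of
\[
\mathcal O^{(j_0)},\ \cL^{(j_1)},\dots,\cL^{(j_k)},\qquad j_0+\dots+j_k=300,\quad j_1,\dots,j_k\ge1 .
\]
Expand each $\cL^{(j)}$ into local variables. If one of the chosen points lies outside $B(o,301\Lambda)$, then an annulus around $o$ of width $\Lambda$ separates the variables into two non-empty groups. By Proposition \ref{prop:mix}, all mixed moments factorize between the groups up to negligible errors, so that cumulant is negligible.

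We may thus replace $\cL^{(j)}$ by $\cL_o^{(j)}$. Subtracting a constant from $\cL_o^{(1)}$ does not change these cumulants. By \eqref{eq:crude} and Step 4,
\[
|\widetilde M^{(300)}(0)|\le LR^{-15}.
\]
Take a grid of curvatures with mesh $\delta=R_0^{-k}$, for a large constant $k$. By Steps 2 and 3, the finite differences of $M$ of order $300$ on this grid are $O(R^{-14}(\delta/K)^{300})$. Newton's formula shows that $M$ is within $O(R^{-14})$ of a polynomial of degree less than $300$ on the grid. The bound on $\widetilde M'$ extends this to the whole interval.
\end{proof}

\section{Long waves: computation of the exponent and proof of Theorem \ref{thm:main}}\label{sec:gauss}

In this section we work in family (I), so $\ell=\ell_1$. On spherical harmonics of degree $l$, the operator $-\Delta$ of $\Sp$ has eigenvalue $k_l^2=l(l+1)/R^2$. We denote by $\hat\eta_l$ the eigenvalue of $\eta_\ell$, and by $P_l$ the Legendre polynomial.

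\subsection{A Gaussian determinant}

\begin{lemma}\label{lem:det}
For every $j$, we have $\hat\eta_l=O((\ell k_l)^{-j})$. Moreover, there are constants $A_1,A_2$ such that, with $\varepsilon=\ell/R$,
\[
\Sigma:=\sum_{l\ge1}(2l+1)\log\Bigl(1+\frac{\hat\eta_l^2}{\ell^2k_l^2}\Bigr)=\frac{A_1}{\varepsilon^2}+\frac43\log\varepsilon+A_2+O(\varepsilon^2).
\]
\end{lemma}

\begin{proof}
The Mehler--Dirichlet formula can be written as
\[
P_l(\cos\alpha)=\frac1\pi\int_{-\pi/2}^{\pi/2}\frac{\cos((l+\frac12)\phi)}{\cos(\phi/2)}\,d\vartheta,\qquad\sin\frac\phi2=\sin\frac\alpha2\,\sin\vartheta .
\]
Integrate it against $\eta_\ell(o,\cdot)$, and put $\phi=\varepsilon b$ and $p(a)=\int_\R\varrho(a^2+a'^2)\,da'$. This gives $\hat\eta_l=E(\varepsilon(l+\frac12),\varepsilon^2)$, where
\[
E(\xi,\varepsilon^2)=\int_{-2}^2\cos(\xi b)\,p\Bigl(\frac2\varepsilon\sin\frac{\varepsilon b}2\Bigr)db .
\]
This is an even Schwartz function of $\xi$, depending smoothly on $\varepsilon^2$, with $E(0,0)=1$. The first claim follows.

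Let $\lambda=\xi^2-\varepsilon^2/4$, which equals $\ell^2k_l^2$ at $\xi=\varepsilon(l+\frac12)$. Let $E_1(\lambda)=\int_1^\infty e^{-a\lambda}\,da/a$. Since $E_1(\lambda)+\log\lambda$ is entire, $\log(1+E^2/\lambda)-E_1(\lambda)$ extends to an even Schwartz function of $\xi$, again smooth in $\varepsilon^2$. By the Euler--Maclaurin formula, its contribution to $\Sigma$ has the form $A_1'\varepsilon^{-2}+A_2'+O(\varepsilon^2)$.

The contribution of $E_1$ is $\int_{\varepsilon^2}^\infty\Theta(a)\,da/a$, where $\Theta(a)=\sum_{l\ge1}(2l+1)e^{-al(l+1)}$. The Euler--Maclaurin formula also gives $\Theta(a)=\frac1a-\frac23+O(a)$ as $a\to0$. The constant $-\frac23$ produces the term $\frac43\log\varepsilon$.
\end{proof}

\subsection{The cost of the confinement}

\begin{proposition}\label{prop:gauss}
We have $\log Z_1-\log Z_0=-\frac12\Sigma+O(R^{-1/20})$.
\end{proposition}

\begin{proof}
In this proof, $\E$ denotes expectation under $\mu(\cdot\mid\cG)$. Let $g$ be a real harmonic of degree $l\ge1$ with $\int g^2=1$, and let $X=\int fg$. By rotation invariance, expectations which are linear in $g$ vanish. Those which are quadratic in $g$ do not depend on its choice. They can be computed by averaging over an orthonormal basis, that is, by the substitution
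\begin{equation}\label{eq:add}
g(x)g(x')\ \longrightarrow\ \frac{P_l(\cos\angle(x,x'))}{4\pi R^2}.
\end{equation}
With $v_l=\E X^2$, we have, up to a negligible error,
\begin{equation}\label{eq:dt}
\partial_t\log Z_t=-t\ell^{-2}\sum_{l\ge1}(2l+1)\hat\eta_l^2\,v_l .
\end{equation}
Let $\kappa=R^{1/200}/\ell$. Since $\sum(2l+1)v_l\le LR^2$, the degrees with $k_l>\kappa$ contribute negligibly by Lemma \ref{lem:det}. We fix a degree with $k=k_l\le\kappa$ and prove that
\begin{equation}\label{eq:var}
v_l=\lambda^{-1}+O(L\kappa^4\lambda^{-2}),\qquad\text{where }\lambda=k^2+t^2\hat\eta_l^2\ell^{-2}.
\end{equation}

We choose $g$ with $|g|\le L/R$, which a normalized Gaussian harmonic satisfies with positive probability. Let $\tilde g$ be its extension to $\R^3$ which is homogeneous of degree $3$. By Bernstein's inequality, the derivatives of $\tilde g$ of order $j\le2$ are $O(L\kappa^j/R)$ near $\Sp$.

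\step{Step 1. Integration by parts.}
Let $\partial F$ denote the derivative of $F(\Pi+\varepsilon g)$ at $\varepsilon=0$. By \eqref{eq:T},
\[
\partial f(y)=g(Ty)\gamma(Ty,y)=\tilde g(y-\nabla\varphi(y)).
\]
Let $\tau_i$ be the support numbers of $\cP$, so that $q+h_i=q\tau_i^3$. For adjacent facets, let $e_{ij}$ be the length of their common edge and $\alpha_{ij}=\angle(x_i,x_j)$. We use two classical formulas, see \cite{Sch}. First, $\partial^2\Vol(\cP)/\partial\tau_i\partial\tau_j=e_{ij}/\sin\alpha_{ij}$ for $i\ne j$. Second, $\frac12\sum_{\text{edges}}e_{ij}\alpha_{ij}$ is the integral of the support function over the unit sphere.

As $V$ is homogeneous of degree one in the variables $q+h_i$, the first formula gives
\begin{equation}\label{eq:hess}
-\partial^2V=\sum_{\text{edges}}\frac{e_{ij}\tau_i\tau_j}{\sin\alpha_{ij}}\Bigl(\frac{g(x_i)}{\tau_i^3}-\frac{g(x_j)}{\tau_j^3}\Bigr)^2 .
\end{equation}
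When $|f|\le L$, we have
\begin{equation}\label{eq:edges}
\tau_i=1+O(L/R^2),\quad\alpha_{ij}\le L/R,\quad|\tau_i-\tau_j|\le L\alpha_{ij}/R,\quad\sum_{\text{edges}}e_{ij}\alpha_{ij}=8\pi+O(L/R^2).
\end{equation}
The third bound is obtained by evaluating both support numbers at a point of the common edge.

Along the shift, $V$ is $C^1$ and piecewise smooth. By \eqref{eq:hess} and \eqref{eq:edges}, $|\partial^2V|\le R^C$ as long as $|f|\le L$. So $F=X$ and $F=\partial V$ are $R^C$-Lipschitz along the shift there. Apply \eqref{eq:shift} to $Fe^\Psi$ multiplied by a Lipschitz cutoff in $\sup|f|$, and differentiate at $\varepsilon=0$. Since $\int g=0$, we get, up to a negligible error,
\begin{equation}\label{eq:ibp}
\E[SF]=\E[\partial F],\qquad S=-\int\Psi'\,\partial f .
\end{equation}

\step{Step 2. The variable $S$ is almost linear.}
On $\cG$ we have $1-\Psi'=\ell^{-2}\eta^2f$. Hence
\[
S=\lambda X+Y_0+Y_1,\qquad Y_0=-\partial V-k^2X,\qquad Y_1=\ell^{-2}\int(\eta^2f)(\partial f-g).
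\]
Both $Y_0$ and $Y_1$ are centered, being linear in $g$. We claim that
\begin{equation}\label{eq:noise}
\E Y_0^2\le L\kappa^4,\qquad\E Y_1^2\le L\kappa^6 .
\end{equation}
For the first bound, write
\[
Y_0=-\int\bigl[\tilde g(y-\nabla\varphi)-g+\nabla g\cdot\nabla\varphi\bigr]+k^2\int g(\varphi-f).
\]
The last term is $O(L\kappa^2/R)$. Between two configurations of $\cG$, the first term changes by at most $L\kappa^2R^{-1}\int|\nabla w|$. This is at most $L\kappa^2(1+\cB)$ by \eqref{eq:cap}, and Lemma \ref{lem:conc} applies.

For the second bound, put $m=\eta^2(f_2-f_1)$. On $\cG^2$ we have $\|\eta(f_2-f_1)\|_2^2\le2\ell^2\cB$. Therefore $\|m\|_2+\ell\|\nabla m\|_2\le C\ell\sqrt{\cB}$. The change of $Y_1$ is
\[
\ell^{-2}\int(\eta^2f_2)(\partial f_2-\partial f_1)+\ell^{-2}\int m\,(\partial f_1-g).
\]
The first term is at most $L\ell^{-2}\kappa R^{-1}\int|\nabla w|\le L\kappa^3(1+\cB)$ in absolute value. In the second, $\partial f_1-g=-\nabla g\cdot\nabla\varphi_1+O(L\kappa^2/R)$, and
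\[
\Bigl|\int m\,\nabla g\cdot\nabla\varphi_1\Bigr|=\Bigl|\int\varphi_1(\nabla m\cdot\nabla g+m\Delta g)\Bigr|\le L\kappa^2\ell\sqrt{\cB}.
\]
The remainder obeys the same bound by the Cauchy--Schwarz inequality. The total change is thus at most $L\kappa^3(1+\cB)$, and Lemma \ref{lem:conc} completes the proof of \eqref{eq:noise}.

\step{Step 3. Two expectations.}
We have $1-P_l(\cos\alpha)=\frac14l(l+1)\alpha^2(1+O(l^2\alpha^2))$. By \eqref{eq:add} and $|Ty-y|\le L$,
\[
\E\,\partial X=\E\int g(y)g(Ty)\gamma(Ty,y)\,dy=1+O(Lk^2).
\]
Under \eqref{eq:add}, the square in \eqref{eq:hess} becomes
\[
\frac{(\tau_i^{-3}-\tau_j^{-3})^2+2\tau_i^{-3}\tau_j^{-3}(1-P_l(\cos\alpha_{ij}))}{4\pi R^2}=\frac{k^2\alpha_{ij}^2}{8\pi}\bigl(1+O(Lk^2)\bigr),
\]
where we used \eqref{eq:edges}. The last relation of \eqref{eq:edges} then gives $-\E\,\partial^2V=k^2+O(Lk^4)$. The terms of order $k^2$ therefore cancel in $\partial Y_0=-\partial^2V-k^2\partial X$. By \eqref{eq:ibp},
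\[
\E[SX]=1+O(L\kappa^2),\qquad\E[SY_0]=O(L\kappa^4).
\]

\step{Step 4. Conclusion.}
From \eqref{eq:noise}, we get $\lambda\E[XY_0]=\E[SY_0]-\E[(Y_0+Y_1)Y_0]=O(L\kappa^4)$. Consequently
\[
\lambda v_l=\E[SX]-\E[XY_0]-\E[XY_1]=1+O\bigl(L\kappa^2+L\kappa^4/\lambda+L\kappa^3\sqrt{v_l}\bigr).
\]
We have $2R^{-2}\le\lambda\le2\kappa^2$ and $R^2\kappa^4=O(R^{-3/50})$. This gives first $v_l\le2/\lambda$, and then \eqref{eq:var}.

Insert \eqref{eq:var} in \eqref{eq:dt} and integrate over $t\in[0,1]$. The main terms give $-\Sigma/2$, up to a negligible error. Since $\int_0^1t\ell^{-2}\hat\eta_l^2\lambda^{-2}\,dt\le k_l^{-2}$, the errors add up to at most
\[
L\kappa^4\sum_{l\ge1,\ k_l\le\kappa}(2l+1)k_l^{-2}\le LR^2\kappa^4=O(R^{-1/20}).\qedhere
\]
\end{proof}

\subsection{From the partition function to the tail: proof of Theorem \ref{thm:main}}

Let $\Xi(a)=a+\log\PR(V\ge a)$. This function is concave by Lemma \ref{lem:coupling}(a). It is non-negative, because $\CO$ contains the centered ball of volume $a/8$ with probability $e^{-a}$. Hence $0\le\Xi'(a)\le\Xi(a)/a$.

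At $t=0$ we have $\Psi=\psi(V)$ on $\cA$. By \eqref{eq:kendall}, up to negligible errors,
\begin{equation}\label{eq:Z0}
Z_0=e^u\,\E e^{\psi(V)}=\int_0^\infty\psi'(a)\exp\Bigl(\Xi(a)-4\pi R^2\,U\Bigl(\frac{a-u}{4\pi R^2}\Bigr)\Bigr)da .
\end{equation}
The middle term is at least $e^{\Xi(u)}$. On the other hand, Proposition \ref{prop:flat} gives
\[
Z_0\le2e^{u+LR^2}\,\PR(\min f\ge-L)\le e^{LR^2}.
\]
As $R$ is arbitrary, we deduce that $\Xi'(a)\le L/R^2$ for $a\ge u/2$.

The second term in the exponent of \eqref{eq:Z0} equals $-(a-u)^2/(8\pi R^2\ell^2)$ for $|a-u|\le2\pi R^2\ell^2$. Beyond that range it decreases with slope $\frac12$. So only $|a-u|\le LR\ell$ matters, and there $\Xi(a)-\Xi(u)$ and $\psi'(a)-1$ are $O(L\ell/R)$. Thus
\[
Z_0=\sqrt8\,\pi R\ell\;e^{\Xi(u)}\bigl(1+O(L\ell/R)\bigr).
\]
Recall that $\ell=\ell_1$ is constant on $[R_0,4R_0]$. By Propositions \ref{prop:reg} and \ref{prop:gauss} and Lemma \ref{lem:det}, the function $\log Z_0+\frac23\log R$ is regular. Therefore
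\[
F(R):=\Xi(4\pi R^4/3)+\tfrac53\log R
\]
is regular on every window $[R_0,4R_0]$. This function no longer depends on $R_0$, which allows us to match the windows.

On $[2^n,2^{n+2}]$, write $F(R)=\sum_{j<300}a_{j,n}R^{2-2j}+O(2^{-n/20})$. Consecutive windows overlap, and all norms on polynomials of bounded degree are equivalent. Hence
\[
|a_{j,n+1}-a_{j,n}|\le C\,2^{n(2j-2-1/20)} .
\]
For $j=0,1$, it follows that $a_{j,n}=a_j+O(2^{n(2j-2-1/20)})$ for some constants $a_j$. For $j\ge2$, summing from a fixed index gives $a_{j,n}=O(2^{n(2j-2-1/20)})$. We conclude that
\[
\Xi(4\pi R^4/3)=a_0R^2-\tfrac53\log R+a_1+O(R^{-1/20}).
\]
Since $\Xi\ge0$, necessarily $a_0>0$. The choice $R^4=6v/\pi$, for which $u=8v$, gives the tail estimate with $c=a_0\sqrt{6/\pi}$ and $A=e^{a_1}(6/\pi)^{-5/12}$.

Finally, $V$ has density $(1-\Xi'(a))\,\PR(V\ge a)$, and $\Xi'(a)=O(a^{-1/2})$. This proves the statement about the density.\qed

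\section{The largest cell: proof of Theorem \ref{thm:max}}\label{sec:max}

We use the shape argument of \cite{Otto}. Let $v=(b_n+x)/8$. Then $\sqrt v=\sqrt{(\log n)/8}+c/16+o(1)$, and Theorem \ref{thm:main} gives $n\,\PR(\Vol(\CO)\ge v)\to e^{-x}$.

Let $r$ be the radius of a ball of volume $v$. Call a cell \emph{round} if its volume is at least $v$ and it lies between the balls of radii $0.99r$ and $2r$ around its nucleus. By \eqref{eq:HRS}, the mean number of nuclei in the cube whose cell has volume at least $v$ without being round tends to $0$. Whether a cell is round depends only on the points within distance $4r$ of its nucleus.

If two cells are round, their nuclei are at least $1.98r$ apart, and the balls of radius $1.98r$ around them contain no other point of $\Phi$. The union of these balls has volume at least $\frac{27}{16}(0.99)^3\,8v\ge\frac32\log n$. By Mecke's formula, the mean number of pairs of round cells with nuclei in the cube and at distance at most $10r$ is $O(n^{-1/2}\log n)$.

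Divide the cube into subcubes of side between $1$ and $2$. For large $n$, each contains at most one nucleus of a round cell. Apply the Chen--Stein bound \cite[Theorem 1]{AGG} to the indicators that they contain one, two subcubes being neighbors when their distance is at most $8r$. Each indicator is independent of the family of its non-neighbors. Over neighboring pairs, the products of the means sum to $O(n^{-1}\log n)$, and the mixed moments of distinct indicators sum to $O(n^{-1/2}\log n)$. The number of round cells therefore converges in law to a Poisson variable of mean $e^{-x}$, which proves the theorem. In particular, the extremal index of the volumes is $1$, whereas that of the distances to the farthest vertex is $\frac16$ in $\R^3$ by \cite{CDE}.\qed

\end{document}
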